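\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\def\O{{\mathcal O}}
\def\E{{\mathcal E}}
\def\P{{\mathbf P}}
\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\p{{\mathfrak p}}
\def\q{{\mathfrak q}}
\def\Kb{{\overline K}}
\def\Sym{\mathrm{Sym}}
\def\Nm{\mathrm{Nm}\,}
\def\qed{\hfill $\square$\par\medskip}
\newcommand{\pf}[1]{\medskip\noindent{\it #1:}\ }
\title{Counting Rational Points on Arbitrary K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a $K3$ surface over a number field $K$, and let $D$ be an
ample divisor with $D^2=d$. Batyrev and Manin predict that for every
$\theta>0$, all but $O(B^\theta)$ of the rational points of height at
most $B$ lie on a fixed finite union of rational curves. We prove this
for every $\theta>3/\sqrt d$, with no further hypothesis on $X$, $D$ or
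$K$. The curves to be removed are the rational curves of degree less
than $\frac23\sqrt d$. Whenever there is such a curve over $K$, we obtain
an asymptotic formula for the counting function of $X$, together with
the corresponding layers of the arithmetic stratification. The main
step is a bound for the number of points on the fibres of a genus one
fibration, proved by applying the determinant method to their vector
extensions.
\end{abstract}

\section{Introduction}

A variety with infinitely many rational points may still have nearly
all of them on a few subvarieties, once the points are ordered by
height. To make this precise, let $X$ be a projective variety over a
number field $K$, let $D$ be an ample divisor, and let $H_D$ be the height
attached to an adelic metric on $\O(D)$. We take heights relative to
$K$, so that $\P^1$ has about $B^2$ points of height at most $B$. For a
locally closed subset $V$ of $X$, put
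\[N_{V,D}(B)=\#\{P\in V(K)\mid H_D(P)\leq B\}.\]
If $X$ is a $K3$ surface, then Batyrev and Manin \cite{BM} conjecture
that for each $\theta>0$ there is a dense open subset $U$ with
$N_{U,D}(B)=O(B^\theta)$. A rational curve of degree $m$ has about
$B^{2/m}$ points \cite{Sch}, so the rational curves of least degree
should account for almost all points of $X$.

The first results dealt with special surfaces. Silverman \cite{Si} and
Baragar \cite{Ba} counted points in orbits of automorphism groups, and
Billard \cite{Bi} estimated the full counting function in one family.
McKinnon \cite{Mc1} found the asymptotics of $N_{X,D}(B)$ for the Kummer
surface of a product of elliptic curves, when $D$ satisfies an explicit
inequality. He later deduced the whole conjecture from Vojta's
conjecture \cite{Mc2}. Tanimoto \cite{Ta} proved an unconditional bound
for $K3$ surfaces of geometric Picard number one, with exponent
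$4\sqrt{8/d+20/d^2}+\epsilon$, where $d=D^2$ and $D$ generates the
Picard group. Andreaus \cite{An} gives bounds for non-uniruled surfaces
under a hypothesis on ranks of abelian varieties.

A second source of bounds is the determinant method of Bombieri and
Pila \cite{BP} and Heath-Brown \cite{HB}, extended to number fields by
Broberg \cite{Br}. Salberger \cite{Sa} showed that on a projective
surface of degree $d$ over $\Q$, all but $O(B^{3/\sqrt d+\epsilon})$ of
the points of height at most $B$ lie on
$O(B^{3/(2\sqrt d)+\epsilon})$ curves of bounded degree. These curves
depend on $B$, and their points remain to be counted. The curves of
degree at least $\frac43\sqrt d$ are harmless. But a $K3$ surface of
very large degree can be covered by genus one curves of small degree
$n$, and for even one of these the method allows $B^{2/n}$ points.

In this paper we show that on every polarized $K3$ surface over every
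number field,
\[N_{U,D}(B)=O(B^{3/\sqrt d+\epsilon}),\]
where $U$ is the complement of the finitely many rational curves of
degree less than $\frac23\sqrt d$ (Theorem 1). Thus, for each fixed
$\theta>0$, the estimate predicted by Batyrev and Manin holds for all
polarized $K3$ surfaces of degree greater than $9/\theta^2$, that is,
outside finitely many families. We do not prove the full conjecture,
which asks for every $\theta>0$ on a single surface. The exponent
$3/\sqrt d$ is Salberger's, and if $X$ has no genus one pencil of degree
less than $\frac43\sqrt d$, our proof is an adaptation of his. What is
new is that the same exponent holds in the presence of such pencils.

The theorem has consequences for the {\it arithmetic stratification}
of \cite{BM}. This is a chain of closed subsets
$\emptyset=W_0\subset W_1\subset\cdots$ in which the $i$th layer $W_i$
contains asymptotically all the points of $X-W_{i-1}$. Corollary 1
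identifies every layer whose exponent exceeds $3/\sqrt d$, and gives an
asymptotic formula for $N_{X,D}(B)$ as soon as there is one. By
Corollary 2, after a finite extension of $K$ this formula holds on an
open cone of polarizations for every $K3$ surface of geometric Picard
number at least five, and for all polarizations in many families.
Corollary 3 treats Enriques surfaces.

The pencils are handled by Theorem 2. A curve of genus one carries a
non-trivial affine line bundle, its vector extension, which contains no
complete curve. We lift the rational points of a fibre to this surface
and apply the determinant method there. On a $K3$ surface, a point of
the fibre over $t\in\P^1(K)$ has about $H(t)^2$ small lifts. Dividing by
this number compensates exactly for the number of fibres of comparable
height. Vector extensions are a standard tool in transcendence theory
(see \cite{Bo}). The closest precedent in counting is the work of
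Ellenberg and Venkatesh \cite{EV}, who combine a gain from the height of
a curve with descent to its unramified covers. Our proof of Theorem 2
uses no descent, and so needs no bounds for ranks or class groups.

\section{Geometric Preliminaries}

Let $X$ be a $K3$ surface over $K$, let $D$ be an ample divisor defined
over $K$, and put $d=D^2$. The degree of a curve $C\subset X$ is $D.C$.
We call $C$ a {\it $K$-rational curve} if it is defined over $K$ and
birational to $\P^1$ over $K$. For the standard facts about $K3$
surfaces used below, see \cite[Chapters 2 and 11]{Hu}.

Call an irreducible curve $C\subset X_\Kb$ {\it small} if
$D.C<\frac43\sqrt d$. The Hodge index theorem gives $C^2<16/9$. Since
$C^2$ is even and at least $-2$, it equals $-2$ or $0$. The intersection
form is negative definite on $D^\perp$, so the small curves fall into
finitely many classes. If $C^2=-2$, then $C$ is smooth of genus zero and
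is alone in its class. If $C^2=0$, then $|C|$ is a base point free pencil
whose general member is smooth of genus one, and all components of its
other members have geometric genus zero. Consequently:

\begin{itemize}
\item the set $\mathcal C$ of small curves of geometric genus zero is
finite;
\item there is a finite set $\Pi$ of genus one fibrations
$X\rightarrow\P^1$, defined over $K$, such that every small curve defined
over $K$ is either in $\mathcal C$ or a smooth fibre of a member of
$\Pi$. All components of their singular fibres belong to $\mathcal C$.
\end{itemize}

Now let $\pi:X\rightarrow\P^1$ be a genus one fibration over $K$, with
fibres $X_t$ of class $F$, and put $n=D.F$. The relative dualizing sheaf
is $\pi^*\O(2)$, so $R^1\pi_*\O_X=\O(-2)$. The Leray spectral sequence
gives $H^1(X,\O(2F))=H^0(\P^1,\O)=K$. A non-zero class defines an
extension
\begin{equation}\label{ext}
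0\longrightarrow\O_X\longrightarrow\E\longrightarrow\O_X(-2F)
\longrightarrow0.
\end{equation}
Since $R^1\pi_*$ commutes with base change, (\ref{ext}) does not split on
any fibre. On a smooth fibre, $\E$ is the rank two bundle of Atiyah
\cite{At}.

Let $Y\rightarrow X$ be the $\P^1$-bundle of rank one quotients of $\E$,
let $\Sigma\subset Y$ be the section given by (\ref{ext}), and put
$Z=Y-\Sigma$. A point of $Z$ is a pair $(P,\phi)$, where $P\in X$ and
$\phi$ is a linear form on the fibre $\E_P$ with $\phi(1)=1$. We call it a
{\it lift} of $P$. The lifts of $P$ form an affine line under $\O(2F)_P$.
We write $Y_t$ and $Z_t$ for the surfaces lying over $X_t$.

If $1,\zeta$ is a local basis of $\E$, then $\zeta$ is a coordinate on the
fibres of $Z\rightarrow X$, and $1/\zeta$ is a local equation for
$\Sigma$. Sections of $\Sym^j\E$ are the functions on $Z$ which are
polynomials of degree at most $j$ in $\zeta$. The filtration by degree has
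quotients $\O(-2iF)$ for $0\leq i\leq j$, and the map
$\Sym^j\E\rightarrow\O(-2jF)$ takes the coefficient of $\zeta^j$.

\begin{lem}\label{basis}
Let $k,s\geq1$ be integers, and put $M=kns$. There are integers
$c_1,\ldots,c_M$ and sections
$\sigma_i\in H^0(X,\O(kD-c_iF)\otimes\Sym^{s-1}\E)$
which restrict on every fibre to a basis of
$H^0(X_t,\O(kD)\otimes\Sym^{s-1}\E)$, and such that
\[\frac1M\sum_{i=1}^M c_i\geq\frac{kd}{2n}-s.\]
\end{lem}

\pf{Proof} Kodaira vanishing gives $H^1(X,\O(kD+jF))=0$ for all $j\geq0$,
so $R^1\pi_*\O(kD)=0$. Hence $\mathcal G=\pi_*\O(kD)$ is a vector bundle
of rank $kn$. By Riemann--Roch its degree is $k^2d/2+2-kn$. The filtration
shows that $R^1\pi_*$ also vanishes on $\O(kD)\otimes\Sym^{s-1}\E$. The
direct image of this sheaf therefore commutes with base change, and is
filtered with quotients $\mathcal G(-2j)$ for $0\leq j<s$. Its rank is
$M$, and its slope is
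\[\frac{kd}{2n}+\frac2{kn}-1-(s-1).\]
Split it as $\bigoplus\O(c_i)$, and let $\sigma_i$ correspond to the
inclusion of the $i$th summand. \qed

Fix $k_0$ such that $k_0D$ is very ample, and fix a basis of
$H^0(X,\O(k_0D))$. For each element $a$ of this basis and each $j\geq0$,
choose
\[\tau_{a,j}\in H^0(X,\O(k_0D+2jF)\otimes\Sym^j\E)\]
whose coefficient of $\zeta^j$ is $a$. This is possible because
$H^1(X,\O(k_0D+2iF))=0$ for $i\geq0$. Note that $\tau_{a,0}=a$.

\begin{lem}\label{poles}
Suppose that $X_t$ is smooth, and let $\Gamma\subset Y_t$ be a
geometrically irreducible complete curve not contained in $\Sigma$. Then
for some $a$, the restrictions of $\tau_{a,0},\tau_{a,1},\ldots$ to
$\Gamma\cap Z$ are linearly independent.
\end{lem}

\pf{Proof} We work over $\Kb$. First, $\Gamma$ meets $\Sigma$. (This is
the property behind a well-known example of Serre; see
\cite[Chapter VI]{Ha}.) Otherwise the normalization $\Gamma'$ of $\Gamma$
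would have a finite map to $X_t$ along which (\ref{ext}) splits. That is
impossible, because the trace shows that
$H^1(X_t,\O)\rightarrow H^1(\Gamma',\O)$ is injective.

Choose a point $Q\in\Gamma'$ over $\Sigma$, and choose $a$ not vanishing
at the image of $Q$ in $X$. If $\zeta$ has a pole of order $p\geq1$ at $Q$,
then $\tau_{a,j}/a$ has a pole of order exactly $jp$. These orders are
distinct. \qed

\section{The Main Theorem}

With $X$, $D$ and $d$ as above, our main result is the following.

\begin{thm}
Let $W$ be the union of the finitely many $K$-rational curves
$C\subset X$ with $D.C<\frac23\sqrt d$, and put $U=X-W$. Then for every
$\epsilon>0$,
\[N_{U,D}(B)=O(B^{3/\sqrt d+\epsilon}).\]
The implied constant depends on $K$, $X$, $H_D$ and $\epsilon$.
\end{thm}

\begin{cor}
Suppose that $W$ is not empty, and let $m_1<\cdots<m_r$ be the degrees of
its components. Let $W_i$ be the union of the components of degree at
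most $m_i$, and put $W_0=\emptyset$. There are constants $\gamma_i>0$ such
that
\[N_{X-W_{i-1},D}(B)\sim N_{W_i-W_{i-1},D}(B)\sim\gamma_iB^{2/m_i}
\qquad(1\leq i\leq r).\]
Thus $W_1,\ldots,W_r$ are the first $r$ layers of the arithmetic
stratification, and $N_{X,D}(B)\sim\gamma_1B^{2/m_1}$.
\end{cor}

\begin{cor}
Let $X$ be a $K3$ surface over $K$. There is a finite extension $K_0/K$,
depending only on $X$, such that over every number field containing
$K_0$ the hypothesis of Corollary 1 holds in the following cases.

\medskip
i) $X_\Kb$ has a smooth rational curve or a genus one fibration, and $D$
lies in a certain non-empty open subcone of the ample cone. The
condition on $X$ holds whenever the geometric Picard number is at least
five.

\medskip
ii) $X_\Kb$ has an involution $\iota$ which fixes at least two rational
curves pointwise, and $D$ is any ample class with $\iota^*D=D$.
\end{cor}

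\begin{cor}
Let $V$ be an Enriques surface over $K$, with an ample divisor $D$. There
is a finite union of $K$-rational curves whose complement $U$ satisfies
$N_{U,D}(B)=O(B^{3/\sqrt{2D^2}+\epsilon})$ for every $\epsilon>0$.
\end{cor}

For example, if $d\geq10$, then a $K3$ surface has only $O(B)$ points of
height at most $B$ off its rational curves of degree one. If it contains
a $K$-rational curve of degree two, their number is asymptotic to a
positive multiple of $B$.

Part ii) of Corollary 2 often covers the entire ample cone. Suppose that
$\mathrm{Pic}(X_\Kb)$ has rank $\rho$ and discriminant group
$(\Z/2\Z)^a$, with $\rho-a\geq4$. By Nikulin \cite{Ni}, there is an
involution which acts trivially on $\mathrm{Pic}(X_\Kb)$ and fixes at
least $(\rho-a)/2$ rational curves pointwise. So the asymptotic formula
holds for every polarization. Part ii) also applies to all the Kummer
surfaces of \cite{Mc1}. There the involution induced by
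$(x,y)\mapsto(x,-y)$ fixes eight rational curves, and acts trivially on
the rank 18 lattice of that paper. Over a large enough field, no
inequality on an ample class in that lattice is needed.

\pf{Proof of Corollary 1} If $C$ is a $K$-rational curve of degree $m$,
then $N_{C,D}(B)\sim\gamma_CB^{2/m}$ with $\gamma_C>0$. This is Schanuel's
theorem on the normalization, in the form given by Peyre \cite{Pe} for
arbitrary adelic metrics. Distinct curves meet in finitely many points,
and $2/m_r>3/\sqrt d$. The corollary now follows from Theorem 1. \qed

\pf{Proof of Corollary 2} By Sterk \cite{St}, the group
$\mathrm{Aut}(X_\Kb)$ is finitely generated and has finitely many orbits
on the smooth rational curves. We may therefore choose $K_0$ so that all
these curves are $K_0$-rational and all divisor classes are represented
over $K_0$. If there is a genus one fibration, we fix one and also make a
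component of one of its singular fibres $K_0$-rational.

For i), the condition $D.C<\frac23\sqrt{D^2}$ defines an open cone, so we
need only find an ample class in it. Let $A$ be ample. If $C$ is a smooth
rational curve, then $A+\frac12(A.C)C$ is nef, has positive square, and is
orthogonal to $C$. Any ample class close to it will do. If $C$ is the
chosen component of a fibre $F$, take $D=A+jF$ with $j$ large.

For ii), the involution is non-symplectic, since it fixes a curve. Its
fixed locus $R$ is a disjoint union of smooth curves, two of which, $R_1$
and $R_2$, are rational. The quotient $q:X_\Kb\rightarrow T$ is a smooth
surface with $q^*K_T=-R$. It has two disjoint curves of negative square,
so its Picard number is at least three. Write $D=q^*A$ with $A$ an ample
$\Q$-divisor class, and let $m$ be the least degree of a smooth rational
curve on $X_\Kb$.

If $C\subset T$ is a $(-1)$-curve, then $(q^*C)^2=-2$. Hence $q^*C$ has a
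component of negative square, which is smooth and rational. This gives
$A.C\geq m/2$. By the cone theorem for surfaces \cite[Chapter 1]{KM}, the
closed cone of curves of $T$ is generated by its $K_T$-non-negative part
and the $(-1)$-curves. So $A+\frac m2K_T$ is nef, and so is its pullback
$G=D-\frac m2R$. Since $G.R_i=D.R_i+m\geq2m$, we get
\[d\geq D^2-G^2=\frac m2(D+G).R\geq\frac m2(D+G).(R_1+R_2)\geq3m^2.\]
Therefore $m\leq\sqrt{d/3}<\frac23\sqrt d$. \qed

\pf{Proof of Corollary 3} By the Chevalley--Weil theorem, every point of
$V(K)$ lifts to one of finitely many twists $q:X\rightarrow V$ of the
\'etale $K3$ double cover. Apply Theorem 1 to each twist, with the divisor
$q^*D$ of square $2D^2$, and remove the images of the curves $W$. \qed

\pf{Proof of Theorem 1} We first set up the determinant method in the
form we need (Lemmas 3 to 5). We then use it on the surfaces $Z_t$ to
count points on fibres (Theorem 2), and finally on $X$ itself.
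Throughout, $B$ is large and $b=\log B$.

Normalize the absolute values of $K$ so that the product formula holds
and a uniformizer at $\p$ has absolute value $1/\Nm\p$. The height on
projective space is $H(z)=\prod_v\max_i|z_i|_v$. Let $S$ be a finite set
of places, containing the archimedean ones, such that $\O_S$ is a
principal ideal domain. All primes below lie outside $S$, and $\O_\p$
denotes the completed local ring. A non-zero $\alpha\in\O_S$ generates an
ideal of norm $\prod_{v\in S}|\alpha|_v$. If this norm is $B^{O(1)}$ and
$\eta>0$ is fixed, then $\alpha$ has $O(1)$ prime factors of norm at least
$B^\eta$.

Say that a set $\mathcal V\subset\O_S^M$ has {\it size at most $\Theta$}
if there are positive numbers $A_{i,v}$ and $T_v(z)$, for $v\in S$, such
that every $z\in\mathcal V$ satisfies
\[|z_i|_v\leq A_{i,v}T_v(z),\qquad
\Big(\prod_{i,v}A_{i,v}\Big)^{1/M}\prod_vT_v(z)\leq\Theta.\]
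Here the $A_{i,v}$ must be independent of $z$. Let $\mu_g(M)$ be the least
possible sum of the degrees of $M$ distinct monomials in $g$ variables.
For $M\geq2$ we have
\begin{equation}\label{mu}
\frac{M}{\mu_1(M)}=\frac2{M-1},\qquad
\frac{M}{\mu_2(M)}=\frac{3}{2\sqrt{2M}}\big(1+O(M^{-1/2})\big).
\end{equation}
The next two lemmas are versions of the arguments of \cite{HB} and
\cite{Br}.

\begin{lem}\label{det}
Let $M\geq2$, let $\mathcal V\subset\O_S^M$ have size at most $\Theta$, and
let $\q$ be a squarefree ideal of $\O_S$. Suppose that for each $\p\mid\q$
there are $f_1,\ldots,f_M\in\O_\p[[u_1,\ldots,u_g]]$ such that every vector
in $\mathcal V$ has the form $\alpha(f_1(u),\ldots,f_M(u))$, with
$\alpha\in\O_\p$ and $u_1,\ldots,u_g\in\p\O_\p$. If
$\Nm\q>c\,\Theta^{M/\mu_g(M)}$, where $c$ depends only on $K$ and $M$,
then $\mathcal V$ lies in a hyperplane of $K^M$.
\end{lem}

\pf{Proof} Let $\Delta$ be the determinant of $M$ vectors of $\mathcal V$.
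The size condition gives $\prod_{v\in S}|\Delta|_v\ll\Theta^M$. For
$\p\mid\q$, expand each $f_i$ into monomials and use multilinearity. A term
vanishes unless its $M$ monomials are distinct, and then it is divisible by
$\p^{\mu_g(M)}$. So $\q^{\mu_g(M)}$ divides $\Delta$, which forces
$\Delta=0$. \qed

The hypothesis at $\p$ holds if the vectors are the values of $M$ sections
of a line bundle at $\O_\p$-points of a scheme, provided that these points
have the same reduction and the scheme is smooth there of relative
dimension $g$.

\begin{lem}\label{curve}
Fix $M\geq2$ and positive numbers $\delta,\kappa,\epsilon$. Let
$\Gamma\subset\P^{M-1}$ be a geometrically integral curve over $K$, of
degree at most $\delta$, which lies in no hyperplane. Suppose that a set of
points of $\Gamma(K)$ of height at most $B^\kappa$ is represented by a set
of vectors of size at most $\Theta$. Then the number of these points is
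\[O\big(B^\epsilon(1+\Theta^{2/(M-1)})\big),\]
uniformly in $\Gamma$ and $\Theta$.
\end{lem}

\pf{Proof} We may assume that there are more than $\delta^2$ points. By
B\'ezout's theorem, a form of degree $\delta$ vanishes on $\Gamma$ if and
only if it vanishes at $\delta^2+1$ of them. By Cramer's rule, the space
$I$ of such forms has a basis whose coefficients are algebraic integers
with all archimedean absolute values $B^{O(1)}$.

Discard the $O(1)$ singular points of $\Gamma$. At a smooth point $z$, the
differentials of the forms in $I$ have rank $M-2$. Indeed, for $M\geq3$ a
general projection to $\P^2$ gives a cone over $\Gamma$ of degree at most
$\delta$ which is smooth at $z$, and the tangent hyperplanes of these cones
cut out the tangent line to $\Gamma$. So, in primitive $\O_S$-coordinates
for $z$, some Jacobian minor of order $M-2$ of our basis is non-zero, and it
has norm $B^{O(1)}$. (For $M=2$ the minor is $1$.)

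Put $Q=B^\epsilon(1+\Theta^{2/(M-1)})$, and choose a sufficiently large but
bounded number of primes with norms in $[Q,2Q]$. For each of our points
$z$, one of these primes $\p$ does not divide the minor. The corresponding
$M-2$ forms then define a scheme over $\O_\p$ which contains $\Gamma$ and is
smooth of relative dimension one at the reduction of $z$. By Lemma
\ref{det}, all our points with this reduction lie in a hyperplane, so there
are at most $\delta$ of them. Finally, the reduction of $\Gamma$ is a curve
of degree at most $\delta$, so only $O(Q)$ residue classes occur for each
prime. \qed

In particular we recover the theorem of Heath-Brown and Broberg: for
geometrically integral curves $\Gamma\subset X$ of bounded degree,
\begin{equation}\label{hb}
N_{\Gamma,D}(B)=O(B^{2/(D.\Gamma)+\epsilon})
\end{equation}
uniformly in $\Gamma$. To see this, embed $X$ by $k_0D$. A birational
projection of $\Gamma$ to the plane shows that the monomials of degree $j$
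span a space of dimension $M\geq jk_0(D.\Gamma)-O(1)$ on $\Gamma$. Choose a
basis among them and apply Lemma \ref{curve}, with $\Theta\ll B^{jk_0}$ and
$j$ large.

The following lemma passes from curves to surfaces. The device of changing
the modulus one prime at a time is taken from Salberger \cite{Sa}.

\begin{lem}\label{surf}
Fix a projective space and positive numbers $\delta,\kappa,\eta$, and let
$0\leq\lambda\leq\kappa$. Let $\mathcal S$ be a set of $K$-points of height
at most $B^\kappa$. Let $\mathcal P$ consist of all but $O(1)$ of the primes
with norm in $[B^\eta,2B^\eta]$. Assume that:

\medskip
a) $\mathcal S$ meets $O(B^{2\eta})$ residue classes modulo each
$\p\in\mathcal P$;

\medskip
b) if $\q$ is a product of distinct primes of $\mathcal P$ and
$\Nm\q\geq B^\lambda$, then the points of $\mathcal S$ in any one class
modulo $\q$ lie on a curve, possibly reducible, of degree at most $\delta$;

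\medskip
c) every irreducible curve over $\Kb$ of degree at most $\delta$ contains
$O(B^\lambda)$ points of $\mathcal S$.

\medskip\noindent
Then $\#\mathcal S=O(B^{2\lambda+6\eta})$. The implied constant depends only
on the fixed data and on the constants in the hypotheses.
\end{lem}

\pf{Proof} Put $l=\lceil\lambda/\eta\rceil+1$. For each product $\q$ of $l$
distinct primes of $\mathcal P$, and each class modulo $\q$, fix a curve as
in b). For $z\in\mathcal S$, fix a geometric component $\Gamma_\q(z)$ through
$z$ of the curve attached to the class of $z$.

Choose a sequence of distinct primes $\p_1,\ldots,\p_{2l}\in\mathcal P$
uniformly at random, and put $\q_i=\p_{i+1}\cdots\p_{i+l}$ for
$0\leq i\leq l$. Call $z$ {\it isolated} if no other point of
$\mathcal S\cap\Gamma_{\q_0}(z)$ is congruent to $z$ modulo $\q_l$. Two
distinct points of $\mathcal S$ are congruent modulo only $O(1)$ primes of
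$\mathcal P$, as one sees from a non-zero $2\times2$ minor of their
coordinates. Conditionally on $\p_1,\ldots,\p_l$, the probability that $z$ is
not isolated is therefore
\[\ll B^\lambda(\#\mathcal P)^{-l}\ll B^{-\eta}(\log B)^l,\]
by c) and the prime ideal theorem. So we can fix the primes in such a way
that at least half of the points of $\mathcal S$ are isolated.

Suppose that $\Gamma_{\q_i}(z)\neq\Gamma_{\q_{i+1}}(z)$ for some $i<l$. The
class of $z$ modulo $\p_{i+1}\cdots\p_{i+l+1}$ determines two curves of degree
at most $\delta$, and $z$ lies on the intersection of two distinct components
of these. By a) and B\'ezout's theorem, there are $O(B^{2\eta(l+1)})$ such
points.

Every other point satisfies $\Gamma_{\q_0}(z)=\Gamma_{\q_l}(z)$. If it is
isolated, then it is determined by its class modulo $\q_l$ and the choice of
one of at most $\delta$ components. This leaves $O(B^{2\eta l})$
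possibilities. Since $\eta(l+1)\leq\lambda+3\eta$, the lemma follows. \qed

In both of our applications, $\mathcal S$ lies on a surface of bounded degree.
It is then enough to check c) for curves which lie on that surface and are
defined over $K$, since any other curve contains $O(1)$ points of
$\mathcal S$ by B\'ezout's theorem.

\begin{thm}
Let $\pi:X\rightarrow\P^1$ be a genus one fibration over $K$ whose fibres
have degree $n$. For $t\in\P^1(K)$ with $X_t$ smooth, put
\[x=2\log H(t),\qquad y=\frac{\log B}{n}-\frac{dx}{4n^2}.\]
Then for every $\epsilon>0$ the following hold, uniformly in $t$.

\medskip
i) $N_{X_t,D}(B)\ll B^\epsilon(1+e^{2y})$.

\medskip
ii) If $y\geq x$, then $N_{X_t,D}(B)\ll B^\epsilon e^{3\sqrt{xy}-x}$.
\end{thm}

\pf{Proof} Fix a projective embedding of $Y$. Enlarge $S$ so that $X$ has a
smooth projective model over $\O_S$ to which $\O(D)$, $\pi$, the sequence
(\ref{ext}) and the embedding of $Y$ all extend, and which induces the metric
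on $\O(D)$ outside $S$. We may also assume that $\pi$ is smooth away from the
zeros of a binary form $R$ over $\O_S$ whose roots correspond to the singular
fibres. At each $v\in S$, fix continuous norms on the other bundles involved.
The spaces $X(K_v)$ are compact, so any fixed section has bounded norm.

We may assume that $\epsilon<1$ and that $X_t$ has a point of height at most
$B$. Since $D$ is ample, this gives $x=O(b)$. Represent $t$ by a primitive
vector $w\in\O_S^2$, regarded as a generator of $\O(-1)_t$, and put
$\|w\|_v=\max_i|w_i|_v$. Then $\prod_{v\in S}\|w\|_v=H(t)$. By the $S$-unit
theorem we can arrange that $\|w\|_v\asymp H(t)^{1/\#S}$ for every $v\in S$.
For each $P\in X_t(K)$, choose a generator $\ell_P$ of the $\O_S$-module
$P^*\O(D)$, so that $H_D(P)=\prod_{v\in S}\|\ell_P\|_v^{-1}$.

\medskip\noindent
{\it Step 1: small lifts.} Call a lift $(P,\phi)$ {\it bounded} if $\phi$ is
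integral over $\O_S$ and $\|\phi\|_v\leq c_0$ for all $v\in S$. We claim that,
for a suitable constant $c_0$ independent of $t$ and $P$,
\begin{equation}\label{lifts}
\mbox{every $P\in X_t(K)$ has $\gg e^x$ bounded lifts.}
\end{equation}
The pullback of (\ref{ext}) to $\O_S$ splits, so $P$ has an integral lift
$\phi_0$. The integral lifts are then $\phi_0+\alpha w^{-2}$ with
$\alpha\in\O_S$. By compactness, for each $v\in S$ there is a lift
$\phi_0+\beta_vw^{-2}$ over $K_v$ of norm $O(1)$. It therefore suffices to
find $\gg e^x$ elements $\alpha\in\O_S$ with
\[|\alpha-\beta_v|_v\ll\|w\|_v^2\qquad(v\in S).\]
Fix a bounded fundamental domain $\Omega$ for $\O_S$ in $\prod_{v\in S}K_v$.
The box with centre $(\beta_v)$ and radii $\|w\|_v^2$ has measure
$\gg H(t)^2=e^x$, so it meets $\gg e^x$ of the translates $\alpha+\Omega$. All
the radii are $\gg1$, so these $\alpha$ satisfy the required inequalities.
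This proves (\ref{lifts}).

Let $\mathcal S$ be the set of all bounded lifts of points $P\in X_t(K)$ with
$H_D(P)\leq B$. The height of a bounded lift with respect to $\O_Y(1)$ is
bounded above, so the points of $\mathcal S$ have height $B^{O(1)}$ in our
embedding of $Y$.

Suppose we are given fixed sections
$\sigma_i\in H^0(X,\O(kD-c_iF)\otimes\Sym^{j_i}\E)$ for $1\leq i\leq M$, scaled
so as to be integral on the model. To $(P,\phi)\in\mathcal S$ attach the vector
with coordinates
\[z_i=\frac{\sigma_i(P,\phi)}{\ell_P^k\,w^{c_i}}\in\O_S.\]
For $v\in S$ we have $|z_i|_v\ll\|w\|_v^{-c_i}\|\ell_P\|_v^{-k}$. Hence the
non-zero vectors among these have height $B^{O(1)}$, and the set of all of them
has size at most $\Theta$, where
\begin{equation}\label{size}
\log\Theta=kb-\frac{x}{2M}\sum_{i=1}^Mc_i+O(1).
\end{equation}
For the sections of Lemma \ref{basis}, this gives
\begin{equation}\label{size2}
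M=kns,\qquad\log\Theta\leq kny+\frac{sx}2+O(1).
\end{equation}

\medskip\noindent
{\it Step 2: proof of i).} Take $s=1$ and $k$ large. The sections of Lemma
\ref{basis} embed $X_t$ in $\P^{kn-1}$ as a curve of degree $kn$ which lies in
no hyperplane. By (\ref{size2}),
\[\frac{2\log\Theta}{kn-1}\leq2y+\frac{2y+x}{kn-1}+O(1)
\leq2y+\epsilon b+O(1).\]
Part i) follows from Lemma \ref{curve}, as $\epsilon$ is arbitrary.

\medskip\noindent
{\it Step 3: curves on the vector extension.} Let $\Gamma\subset Y_t$ be a
geometrically integral curve over $K$ of bounded degree. We claim that
\begin{equation}\label{few}
\#(\mathcal S\cap\Gamma)\ll B^\epsilon e^x.
\end{equation}
We may assume that $\Gamma\not\subset\Sigma$. Choose $a$ as in Lemma
\ref{poles}, and map $\Gamma$ to $\P^m$ by $\tau_{a,0},\ldots,\tau_{a,m}$, where
$m$ is a large fixed integer. The image is a curve which lies in no hyperplane.
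The map is given by sections of $\O(k_0D)\otimes\O_Y(m)$, which has bounded
degree on $\Gamma$. So the image has bounded degree, the section $a$ has $O(1)$
zeros on $\Gamma$, and on the rest of $\Gamma\cap Z$ the map has fibres of
bounded cardinality.

Here $k=k_0$, and the numbers $c_i$ are $0,-2,\ldots,-2m$. Thus (\ref{size})
gives $\Theta\ll B^{k_0}e^{mx/2}$. Lemma \ref{curve} bounds the number of image
points by $O(B^{\epsilon/2+2k_0/m}e^x)$, and (\ref{few}) follows on taking
$m\geq4k_0/\epsilon$.

\medskip\noindent
{\it Step 4: proof of ii).} Assume that $y\geq x$, so that $3\sqrt{xy}-x\geq0$.
If $y<\epsilon^2b$, then i) already gives the bound $O(B^{3\epsilon})$.
Otherwise put $x'=x+\epsilon^2b$, so that $x'\leq2y$. For a large integer $k$,
put
\[r=kn,\qquad s=\lceil2ry/x'\rceil.\]
Since $ny\leq b$, we have $r\leq s\leq2k/\epsilon^2+1$. Once $k$ is fixed, only
finitely many values of $s$ occur, so the constants in (\ref{size2}) are
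independent of $t$ and $B$. We have
\[\log\Theta\leq(2r+1)y+O(1),\qquad
\sqrt{2M}=\sqrt{2rs}\geq2r\sqrt{y/x'}.\]
By (\ref{mu}), and because $y\leq b$,
\[\frac{M}{\mu_2(M)}\log\Theta
\leq\frac32\sqrt{x'y}\,\big(1+O(1/k)\big)+O(1)
\leq\frac32\sqrt{xy}+2\epsilon b+O(1).\]
Here the constant in $O(1/k)$ is absolute, and we have fixed $k$ large in terms
of $\epsilon$.

Define $\lambda$ by $\lambda b=\frac32\sqrt{xy}+3\epsilon b$. We apply Lemma
\ref{surf} to $\mathcal S$ with $\eta=\epsilon$, omitting from $\mathcal P$ the
$O(1)$ primes which divide $R(w)$. At the remaining primes, $Y_t$ reduces to a
$\P^1$-bundle over a smooth curve of genus one, which gives a). At these primes
the points of $\mathcal S$ are $\O_\p$-points of the smooth model of $Z_t$. So
Lemma \ref{det}, with $g=2$, shows that on each class modulo $\q$ some
non-trivial linear combination of the $\sigma_i$ vanishes, as soon as
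$\Nm\q\geq B^\lambda$. By Lemma \ref{basis}, this combination is a non-zero
section of $\O(kD)\otimes\O_Y(s-1)$ on $Y_t$. Its zero locus is a curve of
bounded degree, which gives b). Condition c) follows from (\ref{few}), since
$x\leq\sqrt{xy}$. Hence
\[\#\mathcal S\ll B^{2\lambda+6\epsilon}=B^{12\epsilon}e^{3\sqrt{xy}}.\]
By (\ref{lifts}), $e^xN_{X_t,D}(B)\ll\#\mathcal S$. As $\epsilon$ is arbitrary,
this proves ii). \qed

We can now finish the proof of Theorem 1. Put $\beta=b/\sqrt d$, so that the
bound to be proved is $O(B^\epsilon e^{3\beta})$. For any fibration and any $t$,
the numbers $x$ and $y$ of Theorem 2 satisfy
\begin{equation}\label{xy}
xy=\beta^2-\Big(\beta-\frac{x\sqrt d}{2n}\Big)^2\leq\beta^2.
\end{equation}
Recall the finite sets $\mathcal C$ and $\Pi$ of Section 2. We divide the points
$P\in U(K)$ with $H_D(P)\leq B$ into three cases.

\medskip\noindent
CASE I: $P$ lies on a curve $C\in\mathcal C$. If $C$ is not a $K$-rational
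curve, then it has finitely many $K$-points, since its geometric genus is zero.
If it is $K$-rational and meets $U$, then $D.C\geq\frac23\sqrt d$, and it
contributes $O(B^{3/\sqrt d})$ points.

\medskip\noindent
CASE II: $P$ lies on a smooth fibre $X_t$ of some $\pi\in\Pi$, with
$x\leq2\beta$. By Schanuel's theorem there are $O(e^j)$ values of $t$ with
$j\leq x<j+1$, and there are $O(b)$ integers $j$ to consider. It is therefore
enough to show that
\[e^xN_{X_t,D}(B)\ll B^\epsilon e^{3\beta}.\]
If $y\geq x$, this follows from part ii) of Theorem 2 and (\ref{xy}). If $y<x$,
it follows from part i), provided that $x+2y\leq3\beta$. That inequality is
clear for $x\leq\beta$. For $\beta\leq x\leq2\beta$, (\ref{xy}) gives
\[x+2y\leq x+\frac{2\beta^2}{x}=3\beta+\frac{(x-\beta)(x-2\beta)}{x}
\leq3\beta.\]

\medskip\noindent
CASE III: all other points. Let $\mathcal S$ be the set of these points, embed
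$X$ by $k_0D$, and take $S$ large enough that $X$ has a smooth model over
$\O_S$ in this embedding, to which $\O(D)$ extends. We apply Lemma \ref{surf}
with $\eta=\epsilon$ and $\lambda=3/(2\sqrt d)+\epsilon$. Condition a) is clear.

A basis of $H^0(X,\O(kD))$ has $M=k^2d/2+2$ elements, and its values on
$\mathcal S$ form a set of size at most $\Theta\ll B^k$. By (\ref{mu}),
$kM/\mu_2(M)$ tends to $3/(2\sqrt d)$ as $k$ grows. For large fixed $k$, Lemma
\ref{det} places each class modulo $\q$ on a member of $|kD|$ as soon as
$\Nm\q\geq B^\lambda$. This gives b).

For c), let $\Gamma\subset X$ be a geometrically integral curve over $K$ of
bounded degree which meets $\mathcal S$. If $D.\Gamma\geq\frac43\sqrt d$, then
(\ref{hb}) gives $N_{\Gamma,D}(B)\ll B^\lambda$. Otherwise $\Gamma$ is small.
Since Cases I and II have been excluded, it is a smooth fibre of some
$\pi\in\Pi$ with $x>2\beta$. Then $2y<\beta$ by (\ref{xy}), and part i) of
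Theorem 2 gives $N_{\Gamma,D}(B)\ll B^\epsilon e^\beta\leq B^\lambda$.

Lemma \ref{surf} now yields $\#\mathcal S\ll B^{3/\sqrt d+8\epsilon}$. Since
$\epsilon$ is arbitrary, the three cases together prove Theorem 1. \qed

\end{document}
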